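# Refined Chern–Simons Theory in Genus Two and Rank Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arthamonov and Shakirov proposed a Macdonald deformation of the $SU(2)$ Chern–Simons representation of the genus 2 mapping class group, verified it up to level 8, and left higher rank open. We construct such a deformation for $SU(3)$ at every level $K$. It acts on $\mathrm{Sym}^K\mathbb C^9$, its Dehn twists have the refined eigenvalues, and its torus sector is governed by the $A_2$ Macdonald polynomials. In rank one the same construction yields the Arthamonov–Shakirov representation at all levels. We also prove that for each $N\ge4$ a refinement of this kind cannot exist at large level. So $SU(2)$ and $SU(3)$ are exactly the groups $SU(N)$ that admit one at all levels.

## Introduction

For which gauge groups does refined Chern–Simons theory survive the step from the torus to genus 2? On the torus it exists for every $SU(N)$ [Ki, AgS]. In genus 2, Arthamonov and Shakirov [AS1] wrote down refined Dehn twists for $SU(2)$ and conjectured that they satisfy the mapping class group relations. They later proved that this group acts by automorphisms on the algebra of knot operators [AS2]. That algebra has since been related to the skein algebra [CS], given a cluster structure [A+], and categorified [AMS].

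All this work concerns rank one. In [AS1], tensor product multiplicities were identified as the obstacle to higher rank, and we know of no construction that overcomes it. In large genus, quantum representations are expected to be rigid, and in some cases this is proved [G].

We show that the refinement exists in rank two (Theorem I), and that at large level it exists in no higher rank (Theorem II).

Instead of deforming $6j$ symbols, we deform the flat connection on conformal blocks. Blocks of all levels form a ring, and the connection, multiplied by $K+N$, is a second order differential operator on this ring. On products of level one blocks it therefore has the form $d-\hat r/(K+N)$, where $r$ is determined at level two. For $SU(3)$ in genus 2 the ring has one more generator, of level 3. Multiplying by this generator produces the same connection with $K+3$ replaced by $K+6$. The pencil $d-h\hat r$ is thus flat at two nonzero values of $h$, and hence at all of them. The parameter $h$ turns out to be the Macdonald parameter.

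For $SU(2)$, the connection was computed explicitly by van Geemen and de Jong [GJ]. Shifting the level by multiplying with a distinguished block is an idea of Etingof and Kirillov in genus 1 [EK].

## 1. TQFT representations and conformal blocks

The genus 2 mapping class group $\Gamma_2$ is generated by the mutually conjugate twists $A_1,B_1,A_2,B_2,A_3$ along a chain of five curves. The only relation that we need explicitly is

$$(A_1B_1A_2)^4=A_3^2. \tag{1}$$

Let $P_K$ be the set of integrable weights of $\mathfrak{sl}_N$ at level $K$. A weight $\lambda\in P_K$ has affine Dynkin labels $n=(n_0,\dots,n_{N-1})$ with sum $K$, and conformal weight $\Delta_\lambda=(\lambda,\lambda+2\rho)/(2(K+N))$. We write $\mathcal N_{\lambda\mu\nu}$ for the ordinary, integer fusion coefficients.

Let $H_{K,\lambda}$ be the integrable modules of $\widehat{\mathfrak{sl}}_N$. The Cartan embeddings $H_{K+K',\lambda+\lambda'}\subset H_{K,\lambda}\otimes H_{K',\lambda'}$ make $\mathcal H=\bigoplus H_{K,\lambda}^*$ a commutative ring without zero divisors. The affine Lie algebra acts on it by derivations.

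For a pointed curve $(C,p)$, the conformal blocks $V_{K,\lambda}\subset H_{K,\lambda}^*$ are the invariants of $\mathfrak{sl}_N\otimes\mathcal O(C\setminus p)$. They form a subring, also when $C$ is a stable curve [Ma]. Put $V_K=V_{K,0}$. We use the following known facts.

**(F1)** [TUY, AU] The blocks form vector bundles with a projectively flat connection, whose monodromy is the Reshetikhin–Turaev representation. Along a vector field $\xi$ on the base,

$$\nabla_\xi=\partial_\xi+\frac{Q_\xi}{K+N},$$

where $Q_\xi$ is a normally ordered quadratic expression in the currents, independent of $K$. One has $[\nabla_\xi,X\otimes f]=X\otimes\tilde\xi f$, where $\tilde\xi$ lifts $\xi$ to the family of punctured curves.

**(F2)** [TUY] The bundle $V_K$ extends to $\overline{\mathcal M}_2$, and $\nabla$ has logarithmic poles. Consider an irreducible curve with one node, with normalization $E$ and smoothing parameter $z$. The fibre there is $\bigoplus_\lambda V_K(E;\lambda,\lambda^*)$. The summand $\lambda=0$ is the subspace $V_K(E)\subset\mathcal H$. There is a basis of horizontal sections $z^{\Delta_\lambda}(\phi+O(z))$, where $\phi\in V_K(E;\lambda,\lambda^*)$ is horizontal for the genus 1 connection.

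**(F3)** [MOP, Theorem 3] The boundary classes $\delta_0,\delta_1$ form a basis of $\mathrm{Pic}(\overline{\mathcal M}_2)_{\mathbb Q}$, and the Hodge class is $(\delta_0+2\delta_1)/10$. In this basis, the coefficient of $\delta_0$ in $c_1(V_K^*)/\mathrm{rk}\,V_K$ is

$$s_K=\frac{K(N^2-1)}{20(K+N)}-\sum_\lambda \Delta_\lambda\,\frac{\dim V_K(E;\lambda,\lambda^*)}{\mathrm{rk}\,V_K}.$$

## 2. Unrefined representations for $g=1,2$

The ring $\bigoplus_K V_K$ is the section ring of the determinant bundle on the moduli space of $SL_N$-bundles [BL]. Each $N$-torsion line bundle $u\in J[N]$ acts on it by tensor product, through an operator $U_u$ defined up to a scalar in each degree. On $V_1$ this is the irreducible Heisenberg representation of dimension $N^g$ [BNR].

**For genus 1,** the moduli space is $\mathbb P^{N-1}$ [La]. Hence $V_K=\mathrm{Sym}^KV_1$.

**For genus 2 and $N=2$,** it is $\mathbb P^3$ [NR]. Again $V_K=\mathrm{Sym}^KV_1$.

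**For genus 2 and $N=3$,** it is a double cover of $\mathbb P^8$ branched along a sextic. The covering involution is $\mathcal F\mapsto\iota^*\mathcal F^*$, where $\iota$ is the hyperelliptic involution; see [O] and [Ng, §§1.3, 2.1]. Therefore

$$V_K=\mathrm{Sym}^KV_1\ \oplus\ Y\cdot\mathrm{Sym}^{K-3}V_1 \tag{2}$$

for a line $Y\subset V_3$, and the summands are the eigenspaces of the involution. The involution commutes with $J[3]$. It is horizontal, because $\nabla$ is natural under automorphisms of the curve and under the automorphism $X\mapsto-X^T$ of $\mathfrak{sl}_3$. So both summands are preserved by $J[3]$ and by $\nabla$.

## 3. Refined representations

Put $h=1/(K+N\beta)$, and define

$$q^x=e^{2\pi ihx},\qquad t^x=q^{\beta x}=e^{2\pi ix(1-Kh)/N}.$$

We regard $h\in\mathbb C$ as the parameter. "Generic" means outside a countable set. The refined twist eigenvalues are

$$\theta_\lambda=q^{(\lambda,\lambda)/2}\,t^{(\lambda,\rho)}=\exp 2\pi i\Big(\frac{(\lambda,\rho)}N-\frac{h f(\lambda)}{2N}\Big),\qquad f(\lambda)=\sum_{\alpha>0}(\lambda,\alpha)\big(K-(\lambda,\alpha)\big). \tag{3}$$

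For $N=2,3$, put $\epsilon=(N-1)/(2N)$ and $e_2(n)=\sum_{i<j}n_in_j$. Then $f=(N-1)e_2$ and

$$\theta_\lambda=e^{2\pi i\epsilon(K-n_0)}\,q^{-\epsilon e_2(n)}. \tag{4}$$

**For genus 1,** the refined representation of [AgS] acts on $\mathbb C^{P_K}$. Up to scalars and a change of basis, its two twists are

$$A=\mathrm{diag}(\theta_\lambda),\qquad B=MAM^{-1},\qquad M_{\lambda\mu}=M_\mu(q^\lambda t^\rho), \tag{5}$$

where $M_\mu$ are the Macdonald polynomials. We use Kirillov's description of this pair at integer $\beta$.

**(F4)** [Ki, §5] Let $\beta\ge1$ and $K\ge0$ be integers, and put $k=N(\beta-1)$. The Reshetikhin–Turaev space at level $K+k$ of a torus with one point colored $k\omega_1$ has dimension $|P_K|$. The twists act on it projectively by (5).

**For genus 2,** we make the following definition. Put

$$m_\lambda=\sum_{\mu,\nu\in P_K}\binom{\mathcal N_{\lambda\mu\nu}+1}{2}.$$

A *genus 2 refinement* at the parameter $h$ is a projective representation of $\Gamma_2$ whose generators have lifts with two properties.

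- **(R1)** Each twist has the eigenvalues $\theta_\lambda$, $\lambda\in P_K$, where $\lambda$ is counted $m_\lambda$ times.
- **(R2)** There is a subspace, the *torus sector*, on which $A_3=1$ and on which $A_1,B_1,A_2$ act as scalar multiples of the matrices $A,B,A$ of (5).

For $N=2$ the $m_\lambda$ are the Verlinde multiplicities, and these are the properties of the operators in [AS1]. In general, a coloring of the theta graph contributes $\mathcal N^2=\binom{\mathcal N+1}2+\binom{\mathcal N}2$ dimensions to the TQFT space. For $N=3$ the two terms count the two summands of (2).

**Theorem I.** *Let $N=2$ or $3$, and $K\ge1$. There is a family $\pi_{K,h}$ of projective representations of $\Gamma_2$ on $\mathrm{Sym}^K\mathbb C^{N^2}$, holomorphic in $h\in\mathbb C$, with the following properties.*

*(a) For generic $h$, the representation $\pi_{K,h}$ is a genus 2 refinement.*

*(b) Let $h_0=1/(K+N)$, that is, $t=q$. The level $K$ Reshetikhin–Turaev representation of $SU(2)$ is $\pi_{K,h_0}$. That of $SU(3)$ is the direct sum of $\pi_{K,h_0}$ and $\pi_{K-3,h_0}$.*

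*(c) The whole $SU(3)$ representation deforms to a family of projective representations with summands $\pi_{K,h}$ and $\pi_{K-3,h}$. The deformation is nontrivial for every $K\ge2$.*

Here $\pi_{0,h}$ is one-dimensional, and the second summand is absent for $K<3$. At fixed $h$, lowering $K$ by 3 raises $\beta$ by 1. So the second summand is the refined theory at $\beta+1$.

**Theorem II.** *Let $N\ge4$. For all sufficiently large $K$, there is no genus 2 refinement at any $h\notin\mathbb Q$. This remains true if $m_\lambda$ in (R1) is replaced by the full Verlinde multiplicity $\sum_{\mu,\nu}\mathcal N_{\lambda\mu\nu}^2$.*

**Example: $N=K=3$.** This is the first level with a fusion multiplicity. The TQFT space has dimension $166=165+1$. With $\omega=e^{2\pi i/3}$, a twist acts on the large summand with the following spectrum.

| eigenvalue | $1$ | $q^{-2/3}$ | $\omega q^{-2/3}$ | $\omega^2q^{-2/3}$ | $\omega^2q^{-1}$ |
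|---|---|---|---|---|---|
| multiplicity | 30 | 36 | 36 | 36 | 27 |

## 4. The deformation of the connection

In this section either $g=1$ and $N$ is arbitrary, or $g=2$ and $N\le3$. In each case $V_2=\mathrm{Sym}^2V_1$ over the moduli stack of smooth curves. This bundle has two projective connections: its own, and the one induced from $V_1$. Define a trace-free $\mathrm{End}(\mathrm{Sym}^2V_1)$-valued 1-form $r$ by

$$\nabla^{V_2}=\mathrm{Sym}^2\nabla^{V_1}-\frac{r}{N+2}.$$

Extend $r$ to $\mathrm{Sym}^KV_1$ by

$$\hat r(\phi_1\cdots\phi_K)=\sum_{a<b}r(\phi_a\phi_b)\prod_{c\ne a,b}\phi_c .$$

The extension is trace-free, because $\mathrm{tr}\,\hat r$ is a $GL(V_1)$-invariant linear function of $r$. Our main object is the projective connection

$$\nabla^{K,h}=\mathrm{Sym}^K\nabla^{V_1}-h\,\hat r . \tag{6}$$

It is defined on the moduli stack itself. In a horizontal frame of $V_1$ it reads $d-h\hat r$.

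The first lemma is known [Be]. We include the argument so that it covers a colored point.

**Lemma 1.** *On each $V_{K,\lambda}$, conjugation by $U_u$ changes $\nabla$ only by a scalar form. In particular, $r$ commutes with $J[N]$.*

*Proof.* Locally on the base, trivialize $u^{\oplus N}$ on $C\setminus p$ as an $SL_N$-bundle. This gives a multivalued map $\gamma:C\setminus p\to SL_N$ with central monodromy. A lift of its Laurent expansion to the Kac–Moody group acts on $\mathcal H$ by a ring automorphism, which induces $U_u$.

By the commutation rule in (F1), the operator $\gamma^{-1}\nabla_\xi\gamma-\nabla_\xi-\gamma^{-1}\tilde\xi(\gamma)$ commutes with the affine Lie algebra. It is therefore a scalar on $H^*_{K,\lambda}$. The function $\gamma^{-1}\tilde\xi(\gamma)$ is single-valued on $C\setminus p$, so it annihilates the blocks. This proves the first claim.

It follows that $U_urU_u^{-1}-r$ is scalar. Being trace-free, it is zero. ∎

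**Lemma 2.** *Let $Y\subset V_{k,\lambda}$ be a line subbundle preserved by $\nabla$ and $J[N]$. Suppose that $\nabla$ also preserves $Y\cdot V_1$. Then for every $K$ it preserves $Y\cdot\mathrm{Sym}^KV_1\subset V_{K+k,\lambda}$, and there it is projectively equal to $\nabla^{K,h}$ with $h=1/(K+k+N)$.*

*Proof.* Let $\ell$ be the derivation of $\mathcal H$ that multiplies by the level. Put

$$D=(\ell+N)\nabla_\xi=(\ell+N)\partial_\xi+Q_\xi .$$

This is a locally finite sum of derivations and of products of two derivations. Every such operator satisfies

$$D(\psi_1\cdots\psi_m)=\sum_{a<b}D(\psi_a\psi_b)\prod_{c\ne a,b}\psi_c-(m-2)\sum_aD(\psi_a)\prod_{c\ne a}\psi_c. \tag{7}$$

Restrict to an integral curve of $\xi$. Choose a generator $y$ of $Y$ with $Dy=0$, and a frame of $V_1$ annihilated by $D$. For vectors $\phi_a$ of this frame, the definition of $r$ gives

$$D(\phi_a\phi_b)=\big({-r(\xi)}+\text{scalar}\big)\phi_a\phi_b .$$

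By hypothesis, $D(y\phi)=y\,Z(\phi)$ for some $Z\in\mathrm{End}\,V_1$. Lemma 1 shows that $U_uZU_u^{-1}-Z$ is scalar, and it is trace-free. So $Z$ commutes with the Heisenberg group and is itself scalar. Now (7) gives

$$D(y\phi_1\cdots\phi_K)=y\,\big({-\hat r(\xi)}+\text{scalar}\big)(\phi_1\cdots\phi_K).$$

Multiplication by $y$ is injective, and $D=(K+k+N)\nabla_\xi$ at this level. ∎

**Proposition 3.** *If $g=1$, or if $g=2$ and $N=3$, then $\nabla^{K,h}$ is projectively flat for all $K$ and $h$.*

*Proof.* The curvature of $d-h\hat r$ is

$$-h\,d\hat r+h^2\,\hat r\wedge\hat r. \tag{8}$$

It is trace-free, so it vanishes whenever the connection is projectively flat. If this happens at two distinct nonzero values of $h$, then both coefficients in (8) vanish.

Lemma 2 with $Y=V_0$ gives the value $1/(K+N)$. For $g=2$ and $N=3$, the line $Y$ of (2) gives the second value $1/(K+6)$.

For $g=1$, take $Y=V_{k,k\omega_1}$ with $k=N(\beta-1)$ and $\beta$ a positive integer. By (F4) this is a line, and $Y\cdot\mathrm{Sym}^KV_1=V_{K+k,k\omega_1}$ because the dimensions agree. So Lemma 2 applies and gives all the values $1/(K+N\beta)$. ∎

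**Proposition 4.** *For $g=1$, any $N$ and generic $h$, the monodromy of $\nabla^{K,h}$ is the refined representation (5).*

*Proof.* By the last proof, (F1) and (F4), this holds at $h=1/(K+N\beta)$ for all positive integers $\beta$.

Normalize the two monodromy matrices and the two matrices (5) to have determinant one. All four are meromorphic in $h\in\mathbb C$. After multiplying by one fixed pair of roots of unity, the two pairs are conjugate for infinitely many $\beta$.

The intertwiners between the pairs form the kernel of a meromorphic matrix. Outside a closed discrete set of $h$, this kernel has a fixed meromorphic basis. The points $1/(K+N\beta)$ accumulate at $0$, so almost all of them lie outside that set. Hence some linear combination of the basis has a determinant that is not identically zero. ∎

## 5. Dehn twists and the torus sector

Now let $g=2$ and $N\in\{2,3\}$. At level one, every summand in (F2) has dimension $N$. The conformal weights are $\Delta_0=0$ and $\Delta_i=\epsilon$ for $i\ne0$ in $\mathbb Z/N$. The fusion rules at level two and (F3) give:

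| $N$ | level two weights | their multiplicities | $s_1$ | $s_2$ |
|---|---|---|---|---|
| 2 | $0,\ \frac3{16},\ \frac12$ | $3,\ 4,\ 3$ | $\frac1{20}-\frac18=-\frac3{40}$ | $\frac3{40}-\frac9{40}=-\frac3{20}$ |
| 3 | $0,\ \frac4{15},\ \frac35,\ \frac23$ | $6,\ 18,\ 9,\ 12$ | $\frac1{10}-\frac29=-\frac{11}{90}$ | $\frac4{25}-\frac{91}{225}=-\frac{11}{45}$ |

The next lemma tests the multiplication map by Chern classes, in the spirit of [BGK].

**Lemma 5.** *Multiplication $\mathrm{Sym}^2V_1\to V_2$ is an isomorphism outside $\delta_1$.*

*Proof.* It is an isomorphism on smooth curves, so its determinant has divisor $a\delta_0+b\delta_1$. The table shows that $s_2=2s_1$. Hence $a=0$. ∎

Work near an irreducible one-nodal curve, in a horizontal frame of $V_1$. By Lemma 1, the $U_u$ may be taken constant in this frame. Let $v\in J[N]$ be the vanishing cycle, and let $\tau$ be the level one monodromy around $z=0$.

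**Lemma 6.** *The eigenspaces $V^{(i)}$, $i\in\mathbb Z/N$, of $U_v$ can be numbered cyclically so that $\tau=e^{2\pi i\Delta_i}$ on $V^{(i)}$.*

*Proof.* Conjugation by $\tau$ permutes the $U_u$, up to scalars, by the transvection along $v$. A Gaussian function $\tau_0$ of $U_v$ does the same. So $\tau\tau_0^{-1}$ commutes with all $U_u$ up to scalars, and is proportional to some $U_a$.

By (F2), $\mathrm{tr}\,\tau=N(1+(N-1)e^{2\pi i\epsilon})\ne0$. Since $\mathrm{tr}\,U_u=0$ for $u\neq0$, the class $a$ must be a multiple of $v$. Thus $\tau$ is a function of $U_v$. Its eigenvalue 1 has multiplicity $N$, so it occupies exactly one eigenspace of $U_v$. Call that one $V^{(0)}$. ∎

Write $r_{kl,ij}$ for the block of $r$ that maps $V^{(i)}V^{(j)}$ to $V^{(k)}V^{(l)}$. Put $w=z^{1/N}$.

**Lemma 7.** *Each off-diagonal block of $r$ is $w$ times a form with a logarithmic pole along $w=0$. Each diagonal block is logarithmic in $z$. After adding a constant multiple of $dz/z$ to $r$, the residue of $r_{ij,ij}$ is $0$ for $i=j$ and $-\epsilon$ for $i\ne j$.*

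*Proof.* Put $d_{ij}=\Delta_i+\Delta_j$. By (F2) and Lemmas 5 and 6, the spaces $z^{-d_{ij}}V^{(i)}V^{(j)}$ give a holomorphic frame of $V_2$ at $z=0$. In this frame the connection is $d-\Omega$, where

$$\Omega_{kl,ij}=\delta_{kl,ij}\,d_{ij}\frac{dz}z+\frac{z^{d_{kl}-d_{ij}}}{N+2}\,r_{kl,ij}. \tag{9}$$

By (F2), $\Omega$ is logarithmic. Its residue is semisimple, and its eigenvalues are the level two weights plus a common constant. Add a multiple of $dz/z$ to $r$ to make that constant zero.

Since $r$ commutes with $U_v$, its block $r_{kl,ij}$ vanishes unless $i+j\equiv k+l$. Since it commutes with the rest of $J[N]$, shifting all four indices by 1 changes a block only by constant invertible matrices.

For $N=2$ the off-diagonal blocks join $00$ and $11$, and $d_{kl}-d_{ij}=\pm\frac12$. For $N=3$ they join $ii$ and $jk$, where $\{i,j,k\}=\{0,1,2\}$. Along an orbit of the shift, $d_{kl}-d_{ij}$ then takes the values $\pm(\frac23,-\frac13,-\frac13)$. So every orbit contains a block with $d_{kl}-d_{ij}\in\{-\frac1N,-\frac2N\}$. By (9) this block is $w$ times a logarithmic form, and hence so is the whole orbit.

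It follows that the blocks of $\mathrm{Res}\,\Omega$ with $d_{kl}>d_{ij}$ vanish, so $\mathrm{Res}\,\Omega$ is block triangular. Its diagonal blocks are $d_{ij}+R_{ij}/(N+2)$, where $R_{ij}=\mathrm{Res}\,r_{ij,ij}$. They are semisimple, with eigenvalues among the weights in the table. Also $R_{ij}$ is conjugate to $R_{i+1,j+1}$.

Let $N=3$. If $x$ is an eigenvalue of $R_{00}/5$, then both $x$ and $x+\frac23$ are weights, which forces $x=0$. If $x$ is an eigenvalue of $R_{01}/5$, then both $x+\frac13$ and $x+\frac23$ are weights, which forces $x=-\frac1{15}$. Thus $R_{01}=-\frac13$.

Let $N=2$. In the same way $R_{00}=R_{11}=0$, and these blocks exhaust the weights $0$ and $\frac12$. Hence $\frac14+R_{01}/4=\frac3{16}$, and $R_{01}=-\frac14$. ∎

### Proof of Theorem I

**Flatness.** For $N=3$ this is Proposition 3.

For $N=2$, pull $r$ back to the family $y^2=\prod_{i=1}^6(x-z_i)$, on which $J[2]$ is constant. By Lemma 1, $r$ takes values in the fixed algebra spanned by the operators $U_u\otimes U_u^{-1}$. Let $U_{ij}$, with $U_{ij}^2=1$, belong to the vanishing cycle of $z_i=z_j$. The smoothing parameter there is $(z_i-z_j)^2$ times a unit. By Lemma 7, the trace-free part of

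$$r-\tfrac14\sum_{i<j}U_{ij}\otimes U_{ij}\ d\log(z_i-z_j)$$

is holomorphic outside codimension two, and hence on all of $\mathbb C^6$. It is invariant under dilations, so it vanishes. This recovers the formula of [GJ]:

$$\hat r\equiv\tfrac18\sum_{i<j}L_{ij}^2\,d\log(z_i-z_j)\quad\text{modulo scalars}, \tag{10}$$

where $L_{ij}$ is $U_{ij}$ acting on $\mathrm{Sym}^KV_1$ as a derivation. In particular $d\hat r=0$. Since (8) vanishes at $h_0$, it vanishes identically.

We define $\pi_{K,h}$ as the monodromy of $\nabla^{K,h}$. It is a projective representation of $\pi_1(\mathcal M_2)=\Gamma_2$, and it is holomorphic in $h$.

**Eigenvalues.** Near the nodal curve, $\mathrm{Sym}^KV_1$ is the direct sum of the spaces

$$W_n=\bigotimes_i\mathrm{Sym}^{n_i}V^{(i)}.$$

By Lemma 7, $d-h\hat r$ is logarithmic in $w$, with exponent $-N\epsilon h\,e_2(n)$ on $W_n$. For $h\notin\mathbb Q$, no two exponents differ by a nonzero integer. Let $s$ denote coordinates along the boundary. Then the solutions are

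$$F(w,s)\,z^{-\epsilon he_2}\,\psi(s),$$

with a unique holomorphic normalizing matrix $F$ satisfying $F(0,s)=1$. The leading coefficient $\psi$ is horizontal for the connection induced on $w=0$. By Lemma 7 only the diagonal blocks of $r$ contribute to that connection, so it preserves each $W_n$.

A turn around $z=0$ acts on the frame by $\tau$. So it multiplies the leading coefficient by $\mathrm{Sym}^K\tau\cdot q^{-\epsilon e_2}$. By Lemma 6 and (4), the twist acts on $W_n$ by $\theta_\lambda$.

**Multiplicities.** For $N=2$, $\dim W_n=(n_0+1)(n_1+1)$. This is the number of admissible triples with first color $n_1$, so it equals $m_\lambda$.

For $N=3$, the fusion coefficients, graded by the three sets of affine Dynkin labels, have the generating function [CMW]

$$\Big(1-\prod_{i}a_ib_ic_i\Big)\prod_{i+j+k\equiv0\ (3)}(1-a_ib_jc_k)^{-1}.$$

The coefficients of the second factor count nonnegative integer functions on the plane $\mathbb F_3^2$ with given sums along the lines of three directions. By Fourier transform, two such functions differ by a function that is constant on the three lines of the fourth direction and has total sum zero. So the solutions, if any exist, are indexed by triples of nonnegative integers with some fixed sum $d$. There are $\binom{d+2}2$ of them.

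The first factor then gives $\mathcal N_{\lambda\mu\nu}=\binom{d+2}2-\binom{d+1}2=d+1$. Thus the number of solutions is $\binom{\mathcal N_{\lambda\mu\nu}+1}2$. Summing over $\mu$ and $\nu$, we obtain

$$m_\lambda=\prod_i\binom{n_i+2}2=\dim W_n .$$

This proves (R1).

**The torus sector.** Pinch the curve of $A_3$. Take the solutions whose leading coefficient lies in $W_{(K,0,\dots)}=\mathrm{Sym}^KV^{(0)}$. On them $A_3=1$. This subspace is defined canonically along the locus of irreducible one-nodal curves. It is therefore preserved by $A_1,B_1,A_2$, which are represented by loops near that locus. On the normalization $E$ these three twists become $A,B,A$.

By (F2), at $z=0$ we have $V^{(0)}=V_1(E)$ and $\mathrm{Sym}^2V^{(0)}=V_2(E)$, each with its genus 1 connection. By (9), the restriction of $r_{00,00}$ to $z=0$ is therefore the genus 1 form $r$, up to a scalar. So the leading coefficients are horizontal for the genus 1 connection $\nabla^{K,h}$. Proposition 4 now gives (R2), and part (a) is proved.

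**Parts (b) and (c).** Part (b) follows from Section 2, Lemma 2 and (F1).

For (c), equip the bundle (2) with the connection $\nabla-(h-h_0)(\hat r\oplus\hat r)$. Since $d\hat r=\hat r\wedge\hat r=0$ on both summands, it has the same scalar curvature as $\nabla$. For $K\ge2$ the function $e_2(n)$ is not constant. Hence the ratios of twist eigenvalues vary with $h$, and the deformation is nontrivial. ∎

## 6. Rank three and higher

We now prove Theorem II. Let $\bar f_1$ be the uniform average of $f$ over $P_K$. Let $\bar f_2$ be its average weighted by the multiplicities in (R1).

**Lemma 8.** *If a genus 2 refinement exists at some $h\notin\mathbb Q$, then $5\bar f_2=6\bar f_1$.*

*Proof.* Multiplication by each scalar in (R2) maps the finite set $\{\theta_\lambda\}$ into itself. So these scalars are roots of unity.

By (1), $(A_1B_1A_2)^4=e^{2\pi i\gamma}A_3^2$ for some $\gamma\in\mathbb C$. Take determinants on the torus sector and on the whole space. By (3),

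$$\gamma\equiv-\frac{h}{2N}\,12\bar f_1\equiv-\frac h{2N}\,10\bar f_2\pmod{\mathbb Q}.$$

Both averages are rational and $h$ is not. ∎

In the example of Section 3, the two averages of $e_2$ are $15/10$ and $297/165$. Their ratio is $5:6$, as the lemma requires.

*Proof of Theorem II.* Fix $N\ge4$, put $\kappa=K+N$, and let $K\to\infty$. The coordinates of $\lambda+\rho$ form an $N$-element subset $\{l_i\}$ of $\mathbb Z/\kappa$, up to translation. Put $\varphi(d)=d(\kappa-d)$ for $0\le d<\kappa$. Then

$$f(\lambda)=\sum_{i<j}\varphi(l_i-l_j)+O(\kappa).$$

For uniformly distributed $\lambda$, the difference of two randomly chosen elements of the subset is uniform on the nonzero residues. Hence

$$\bar f_1=\binom N2\frac{\kappa^2}6+O(\kappa).$$

First take the full multiplicities $\sum_{\mu,\nu}\mathcal N_{\lambda\mu\nu}^2=\sum_\mu|S_{\lambda\mu}/S_{0\mu}|^2$, where $S$ is the unrefined $S$-matrix. Then $\bar f_2$ is a convex combination of the numbers

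$$F(\mu)=\sum_\lambda|S_{\lambda\mu}|^2f(\lambda).$$

Let $\{l'_j\}$ be the subset belonging to $\mu$. The probability $|S_{\lambda\mu}|^2$ is proportional to $|\det(e^{2\pi i l_al'_b/\kappa})|^2$. Expanding the determinant and using orthogonality of characters gives

$$F(\mu)=\frac1\kappa\sum_{i<j}\big(\hat\varphi(0)-\hat\varphi(l'_i-l'_j)\big)+O(\kappa).$$

Here $\hat\varphi(0)=\kappa(\kappa^2-1)/6$, and $\hat\varphi(k)=-\kappa/(2\sin^2(\pi k/\kappa))$ for $k\neq0$. Therefore

$$F(\mu)-\bar f_1=\frac12\sum_{i<j}\sin^{-2}\frac{\pi(l'_i-l'_j)}\kappa+O(\kappa)\ \le\ \frac{\kappa^2}{2\pi^2}\sum_{d=1}^{N-1}\frac{N-d}{d^2}+O(\kappa).$$

For the inequality, number the points starting from their largest gap. The cyclic distance between $l'_i$ and $l'_j$ is then at least $\min(|i-j|,\kappa/N)$.

Lemma 8 requires $\bar f_2-\bar f_1=\binom N2\kappa^2/30+O(\kappa)$. For large $\kappa$ this is impossible, because

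$$\sum_{d=1}^{N-1}\frac{N-d}{d^2}<\binom N2\frac{\pi^2}{15}.$$

For $N=4$ this inequality reads $65/18<2\pi^2/5$. For $N\ge5$ its left side is less than $(N-1)\pi^2/6$, which is at most its right side.

Now take the multiplicities $m_\lambda=\frac12\sum(\mathcal N^2+\mathcal N)$. Summing over all triples, the Cauchy–Schwarz inequality gives

$$\sum\mathcal N\le|P_K|^{3/2}\Big(\sum\mathcal N^2\Big)^{1/2}.$$

We have $|P_K|^3=O(\kappa^{3N-3})$ and $\sum\mathcal N^2\ge S_{00}^{-2}\ge \mathrm{const}\cdot\kappa^{N^2-1}$. So $\sum\mathcal N=o(\sum\mathcal N^2)$. The average $\bar f_2$ therefore changes only by $o(\kappa^2)$, and the contradiction remains. ∎

## 7. The knot operators in rank one

It remains to compare $\pi_{K,h}$ for $N=2$ with the operators of Arthamonov and Shakirov. The comparison is of Kohno–Drinfeld type; see [BM] for a closely related theorem.

Consider functions on the level $K$ admissible triples $(j_1,j_2,j_3)$, and put $x_k=q^{j_k/2}t^{1/2}$. The knot operators of [AS2] along the chain of five curves are

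$$\mathcal O_{2k-1}=x_k+x_k^{-1},\qquad \mathcal O_2=\sum_{a,b=\pm1}ab\,\frac{(1-t^{1/2}x_3x_1^ax_2^b)(1-t^{1/2}x_3^{-1}x_1^ax_2^b)}{t^{1/2}x_1^ax_2^b(x_1-x_1^{-1})(x_2-x_2^{-1})}\,\mathsf T_1^a\mathsf T_2^b .$$

Here $\mathsf T_k$ raises $j_k$ by one, and $\mathcal O_4$ is obtained from $\mathcal O_2$ by exchanging the indices 1 and 3. A coefficient vanishes whenever its shift leaves the admissible set, so the operators are well defined. By [AS2, §3], they commute for $|i-j|>1$, and for $|i-j|=1$ they satisfy

$$\mathcal O_i^2\mathcal O_j-(q^{1/2}+q^{-1/2})\mathcal O_i\mathcal O_j\mathcal O_i+\mathcal O_j\mathcal O_i^2=-(q^{1/2}-q^{-1/2})^2\mathcal O_j. \tag{11}$$

Let $\Theta$ be the polynomial of degree at most $K$ that takes the value $\theta_j$ at $q^{j/2}t^{1/2}+q^{-j/2}t^{-1/2}$, for $0\le j\le K$. In [AS1], each twist is, up to a scalar, this function of the corresponding knot operator.

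**Proposition 9.** *For every $K$ and small generic $h$, the five operators $\Theta(\mathcal O_i)$ are simultaneously conjugate, up to scalars, to the twists of $\pi_{K,h}$. Hence they satisfy all the relations of Conjecture I of [AS1], identically in $h$.*

*Proof.* The connection (10) is of Knizhnik–Zamolodchikov type. Each bracketing of the six points identifies its solution space with the fibre, and changes of bracketing are given by associators [D].

Put $L_i=L_{i,i+1}$, with the sign chosen so that it equals $K-2j$ on the color $j$. It commutes with $L_{kl}^2$ and with $L_{ik}^2+L_{i+1,k}^2$ for $k,l\notin\{i,i+1\}$. So all bracketings that contain the pair $(i,i+1)$ turn $L_i$ into the same operator $\mathcal L_i$ on solutions.

Put $\mathcal O'_i=2\sin(\pi h\mathcal L_i/2)$. On the color $j$ it equals $q^{j/2}t^{1/2}+q^{-j/2}t^{-1/2}$. So the $i$-th twist of $\pi_{K,h}$ is $\Theta(\mathcal O'_i)$. For $|i-j|>1$, one bracketing contains both pairs, and hence $\mathcal O'_i$ and $\mathcal O'_j$ commute.

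An adjacent pair $(\mathcal L_i,\mathcal L_{i+1})$ is conjugate to $(L_i,\Phi^{-1}L_{i+1}\Phi)$, where $\Phi$ is an associator in $L_i^2$ and $L_{i+1}^2$. The operators $L_i,L_{i+1}$ generate $\mathfrak{sl}_2$. So (11) for the $\mathcal O'_i$ amounts to universal identities in $U(\mathfrak{sl}_2)[[h]]$. It suffices to check these on $\mathrm{Sym}^k\mathbb C^2$ for odd $k$, since these modules separate the elements of $U(\mathfrak{sl}_2)$.

This module is the torus sector of $\pi_{k,h}$. For odd $k$ and $h\notin\mathbb Q$, the $\theta_j$ are distinct, and the only roots of unity among them are $1$ and $i^k$. So the scalars in (R2) equal 1. By (5), $\mathcal O'_1$ and $\mathcal O'_2$ act there as $x+x^{-1}$ and the $A_1$ Macdonald operator, restricted to the points $x=q^{j/2}t^{1/2}$. These satisfy (11).

Thus both $\mathcal O_i/(\pi h)$ and $\mathcal O'_i/(\pi h)$ satisfy the same relations. Both are holomorphic at $h=0$. For the first family, note that $x_k,t^{1/2}\to i$, so one factor in each numerator vanishes at $h=0$. In the limit the relations become

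$$[X_i,[X_i,X_{i\pm1}]]=4X_{i\pm1},\qquad [X_i,X_j]=0\quad(|i-j|>1),$$

which is a presentation of $\mathfrak{so}_6$ [Ber].

In both limits, the Cartan elements $X_1,X_3,X_5$ have the weights $(K-2j_1,K-2j_2,K-2j_3)$, once for each admissible triple. For $\mathrm{Sym}^KV_1$ this holds because an admissible triple is uniquely a sum of $K$ of the level one triples $000,110,101,011$. So the two $\mathfrak{so}_6$-modules are isomorphic.

The obstruction to extending an isomorphism by one order in $h$ lies in $H^1(\mathfrak{so}_6,\mathrm{End}\,\mathrm{Sym}^KV_1)=0$. The two families are therefore conjugate over $\mathbb C((h))$, and hence over the subfield of meromorphic germs. This proves the first claim. The relations among the $\Theta(\mathcal O_i)$ are meromorphic identities in $h$, which gives the second. ∎

## 8. Discussion

**• Small levels.** Theorem II leaves finitely many levels open for each $N\ge4$. Level–rank duality suggests that refinements exist for $K\le3$ and every $N$. We have not proved this, nor excluded sporadic cases with $N,K\ge4$.

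**• Macdonald duality.** Proposition 9 proves the relations of [AS1] with the deformed squared $6j$ symbols read off from the explicit knot operators. We do not address whether the Macdonald duality equation determines those symbols uniquely at every level.

**• A genus 2 DAHA of type $A_2$.** The decomposition into the spaces $W_n$ assigns colors to each oriented nonseparating curve. Letting $M_\mu(q^\lambda t^\rho)$ act on the color $\lambda$ defines refined $SU(3)$ knot operators. Finding their matrix elements for independent $q$ and $t$ would give a rank two version of the algebra of [AS2].
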